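\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\prob{{\mathbb P}}
\def\<{\langle}
\def\>{\rangle}
\def\ve{\varepsilon}
\def\normal{{\sf N}}
\def\sd{{\rm sd}}
\def\op{{\rm op}}
\def\tG{\tilde G}
\def\one{{\bf 1}}
\def\ca{{\sf a}}
\def\cH{{\mathcal H}}
\def\cS{{\mathcal S}}

\begin{document}

\title{State evolution for all iterations at once,\\ with applications to compressed sensing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
State evolution is a scalar recursion that predicts the behavior of approximate message passing (AMP). Bayati and Montanari proved the prediction for gaussian matrices and a fixed number of iterations. For particular algorithms, later work reached a number of iterations that is almost linear in the dimension.

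We remove the restriction on the number of iterations. Suppose that state evolution converges to an attracting fixed point which satisfies the strict de Almeida--Thouless condition. Then, outside an event of exponentially small probability, it is accurate at all iterations simultaneously. The non-linearities need not be smooth or monotone. As a consequence, AMP with suitably tuned soft thresholding converges geometrically to the exact signal on a noiseless instance of large fixed size, everywhere below the Donoho--Tanner boundary.

The proof conditions on a bounded number of iterations only. The remaining ones form a system that forgets its past and is driven by finitely many scalars per step.
\end{abstract}

\section{Introduction and main results}

Consider the problem of estimating $x_0\in\R^N$ from $y=Ax_0+w$, where $A$ is a known $n\times N$ matrix and $w\in\R^n$ is noise. The \emph{approximate message passing (AMP)} algorithm of \cite{DMM09} starts from $x^0=0$, $z^0=y$, and iterates
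\begin{align}
x^{t+1}&=\eta_t(A^*z^t+x^t)\,,\label{eq:amp}\\
z^{t+1}&=y-Ax^{t+1}+\frac{z^t}{n}\sum_{i=1}^N\eta_t'\big((A^*z^t+x^t)_i\big)\,.\nonumber
\end{align}
Here $A^*$ is the transpose, and the functions $\eta_t:\R\to\R$ act on each coordinate.

The main theorem of Bayati and Montanari \cite{BM11} describes $x^t$ when $A$ is gaussian, $t$ is fixed and $N\to\infty$. The description is given by a scalar recursion called state evolution. An actual run takes the limits in the other order: the instance is fixed and $t$ grows. Three questions are therefore left open.
\begin{itemize}
\item[(1)] Can AMP follow state evolution for a long time and then drift away?
\item[(2)] Is the prediction valid at an arbitrary stopping time chosen from the data?
\item[(3)] If the predicted error tends to zero, does $x^t$ converge to $x_0$ on the given instance?
\end{itemize}
The known extensions of state evolution to growing $t$ stop before $t$ reaches the dimension (see Section \ref{sec:related}). We prove that, under two scalar stability conditions, the convergence in \cite{BM11} is \emph{uniform over all $t\ge0$}. This settles (1) and (2) under those conditions, and it leads to a positive answer to (3) for soft thresholding.

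Section \ref{sec:examples} checks the conditions for the three examples of \cite{BM11}. Section \ref{sec:proof} proves a more general theorem, and Section \ref{sec:sym} applies it to symmetric matrices.

\subsection{Main result}\label{sec:main}

Let $A=A(N)$ have i.i.d.\ $\normal(0,1/n)$ entries, with $n/N\to\delta\in(0,\infty)$. Let $x_0=x_0(N)$ and $w=w(N)$ be deterministic. (Random vectors independent of $A$ are treated by conditioning.) We assume that their empirical distributions converge to the laws of $X_0$ and $W$ in the Wasserstein distance $W_2$, that is, weakly and in second moment. Set $\sigma^2=\E W^2$ and assume $\E X_0^2>0$.

The functions $\eta_t$ are non-constant, have a common Lipschitz constant $L$, and converge pointwise to a non-constant function $\eta$. Where a derivative does not exist, it is assigned (measurably) a value in $[-L,L]$. We assume that, for almost every $x$, the functions $\eta_t'$ and $\eta'$ are continuous at $x$, and $\eta_t'(x_t)\to\eta'(x)$ whenever $x_t\to x$. Soft thresholding with convergent thresholds is an example.

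With $Z\sim\normal(0,1)$ independent of $X_0$, state evolution is defined by $\tau_0^2=\sigma^2+\E X_0^2/\delta$ and
\[
\tau_{t+1}^2=\Phi_t(\tau_t^2)\,,\qquad \Phi_t(v)\equiv\sigma^2+\frac1\delta\,\E\big\{[\eta_t(X_0+\sqrt v Z)-X_0]^2\big\}\,.
\]
Let $\Phi$ be the same map with $\eta$ in place of $\eta_t$. A fixed point of a map is \emph{attracting} if the iterates of the map converge to it uniformly on a neighborhood. Suppose that $\tau_t\to\tau_*\in(0,\infty)$. The stability conditions are:
\begin{itemize}
\item[(S1)] $\tau_*^2$ is an attracting fixed point of $\Phi$;
\item[(S2)] $\kappa_*\equiv\delta^{-1}\E\{\eta'(X_0+\tau_*Z)^2\}<1$.
\end{itemize}
We say that an event holds \emph{with overwhelming probability (w.o.p.)} if it fails with probability at most $e^{-cN}$, for some $c>0$ and all large $N$. A function $\psi$ is pseudo-Lipschitz of order $2$ if $|\psi(x)-\psi(x')|\le C(1+|x|+|x'|)|x-x'|$.

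\begin{theorem}\label{thm:main}
In the above setting, assume that $\tau_t\to\tau_*\in(0,\infty)$ and that (S1), (S2) hold. Then, for every $\psi:\R^2\to\R$ pseudo-Lipschitz of order $2$ and every $\ve>0$, with overwhelming probability
\begin{equation}\label{eq:main}
\sup_{t\ge0}\Big|\frac1N\sum_{i=1}^N\psi(x_i^{t+1},x_{0,i})-\E\,\psi\big(\eta_t(X_0+\tau_tZ),X_0\big)\Big|\le\ve\,.
\end{equation}
In particular, the supremum tends to $0$ almost surely. Further, there is $T=T(\ve)$, independent of $N$, such that with overwhelming probability
\begin{equation}\label{eq:freeze}
\sup_{t,t'\ge T}\frac1N\|x^t-x^{t'}\|_2^2\le\ve\,.
\end{equation}
\end{theorem}

The case $\tau_*=0$ arises in noiseless compressed sensing. After a rescaling, it is covered by the general form of the theorem (Theorem \ref{thm:general}), and the accuracy becomes multiplicative. Let $\eta(x;\theta)={\rm sign}(x)(|x|-\theta)_+$.

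\begin{corollary}[Exact reconstruction]\label{cor:exact}
Let $A$ and $x_0$ be as above, and $w=0$. Assume that the fraction of non-zero entries of $x_0$ converges to $\xi\equiv\prob\{X_0\ne0\}\in(0,1)$. Define
\[
R(\alpha)=\xi(1+\alpha^2)+(1-\xi)\,\E\{\eta(Z;\alpha)^2\}\,.
\]
Choose $\alpha>0$ with $R(\alpha)<\delta$ and $R'(\alpha)>0$, and let $\eta_t=\eta(\,\cdot\,;\alpha\tau_t)$. Then $\tau_t^2\le(R(\alpha)/\delta)^t\tau_0^2$ and, for every $\ve>0$, with overwhelming probability
\[
(1-\ve)\,\delta\tau_t^2\le\frac1N\|x^t-x_0\|_2^2\le(1+\ve)\,\delta\tau_t^2\qquad\text{for all }t\ge0\,.
\]
On this event $x^t\to x_0$ geometrically as $t\to\infty$, with $N$ fixed.
\end{corollary}

Since $R$ is strictly convex, such an $\alpha$ exists exactly when $\delta>\min_\alpha R(\alpha)$. This is the Donoho--Tanner condition for $\ell_1$ reconstruction \cite{DT09,DMM09,BLM15}. The corollary is proved in Section \ref{sec:corproof}.

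\subsection{The stability conditions}\label{sec:conditions}

Condition (S1) holds as soon as $\Phi'(\tau_*^2)<1$. Indeed, differentiating the gaussian density gives
\begin{equation}\label{eq:half}
\Phi'(v)=\frac{1}{2\delta v}\E\big\{(Z^2-1)[\eta(X_0+\sqrt vZ)-X_0]^2\big\}\ge-\frac{\Phi(v)}{2v}\,,
\end{equation}
so the derivative at a fixed point is at least $-1/2$. Condition (S2) is the de Almeida--Thouless condition \cite{AT78,Bol14}. The following partial converse is proved in Appendix \ref{app:converse}.

\begin{proposition}\label{prop:converse}
Keep the assumptions of Theorem \ref{thm:main} other than (S1) and (S2).
\begin{itemize}
\item[(a)] If $\kappa_*>1$, then \eqref{eq:freeze} fails for some $\ve>0$ and every $T$.
\item[(b)] If $\sigma>0$, the maps $\Phi_t$ are non-decreasing, and (S1) fails, then \eqref{eq:main} fails for some $\psi$, some $\ve>0$, and some noise sequence with the same limit law.
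\end{itemize}
\end{proposition}

We do not know for how long state evolution remains accurate when $\kappa_*\ge1$. Theorem \ref{thm:main} gives no rate in $N$ for $\ve$, and it does not assert that $x^t$ has an exact limit in the noisy case. It treats test functions of order $2$, whereas \cite{BM11} allows higher orders at fixed $t$ under higher moment assumptions.

\subsection{Uniformity in time: the basic intuition}

Perturb the algorithm at a late time. The perturbation is then multiplied alternately by $A$ and $A^*$, and by the diagonal matrix of slopes of $\eta$. If $A$ were drawn afresh at each step, its squared norm would shrink by the factor $\kappa_*$ per iteration. The last term of \eqref{eq:amp}, known as the Onsager term, cancels the backtracking contributions. As a result, the same rate holds for a single matrix $A$, even for the worst perturbation.

This argument ignores the dependence of the slopes on $A$, and the response of the Onsager coefficient. Both effects are confined to finitely many directions. One of these changes the effective noise level $\tau_t^2$, and it is controlled by (S1). The proof shows that the others cause no instability.

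\subsection{Related literature}\label{sec:related}

The proof in \cite{BM11} uses the conditioning technique of Bolthausen \cite{Bol14}. For fixed $t$, the result has been extended to iterations with memory \cite{JM13,CMW20} and to non-gaussian matrices; see \cite{BLM15} and, recently, \cite{DK26}. We consider gaussian matrices only.

Rush and Venkataramanan \cite{RV18} allowed $t=o(\log n/\log\log n)$. Other general finite-sample bounds, which also deteriorate with $t$, appear in \cite{BHX25,Ree25}. The longest horizons known to us are those of Li and Wei \cite{LW22,LW24} and Li, Fan and Wei \cite{LFW23}. For sparse and robust regression, \cite{LW24} gives a gaussian approximation with error of order $(t\log^2n/n)^{1/3}$, for $t$ up to order $n/\log^4n$. That result has a rate, which ours lacks. Its method introduces a new gaussian vector at each iteration, and is limited to $t\le\min(n,N)$.

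The closest result with $t\to\infty$ at fixed dimension is due to Celentano, Fan and Mei \cite{CFM23}, for ${\mathbb Z}_2$-synchronization. They prove that AMP converges when the signal-to-noise ratio is large enough. Above the recovery threshold in general, they prove stability of the fixed point in a neighborhood of unspecified size. Local stability of a modified AMP for the LASSO is proved in \cite{MKSB20}. Such neighborhoods are not known to be reached by the algorithm. We need, and obtain, control on a neighborhood of radius proportional to $\sqrt N$.

Several of our ingredients are borrowed. Bolthausen \cite{Bol14} identified (S2) as the condition for the iterates to settle when $N\to\infty$ is taken first. Lemma \ref{lem:limit}$(b)$, $(c)$ and Proposition \ref{prop:converse}$(a)$ are versions of his observation. Celentano \cite{Cel24} conditions on finitely many AMP iterates in order to study a neighborhood of the last one, where he proves convexity of a free energy. We condition in the same way, but use no free energy. The response coefficients in Section \ref{sec:step3} are those of dynamical mean field theory \cite{CCM21}. The reduction to finitely many driving scalars resembles the determining modes of \cite{FP67}. Appendix \ref{app:linear} uses strong asymptotic freeness \cite{Mal12,FSW21} and the argument behind the Haagerup--Bo\.zejko inequality for Wick products \cite{BS98}.

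\section{Examples}\label{sec:examples}

Throughout this section $\sigma>0$.

\subsection{Linear estimation}

Let $\eta_t(x)=\gamma_tx$, with $\gamma_t\ne0$ and $\gamma_t\to\gamma\ne0$. Then $\Phi$ is affine with slope $\kappa_*=\gamma^2/\delta$. If $\tau_t$ converges, the fixed point equation gives $\tau_*^2\ge\sigma^2+\kappa_*\tau_*^2$, so $\kappa_*<1$. Thus Theorem \ref{thm:main} applies whenever state evolution converges.

\subsection{Compressed sensing via soft thresholding}

Let $\eta_t=\eta(\,\cdot\,;\theta_t)$, and suppose that $\theta_t\to\theta>0$ and $\tau_t\to\tau_*$. Then $\kappa_*=\delta^{-1}\prob\{|X_0+\tau_*Z|>\theta\}$. With $\phi$ the standard gaussian density, two integrations by parts in \eqref{eq:half} give
\[
\Phi'(\tau_*^2)=\kappa_*-\frac1{\delta\tau_*}\E\Big\{X_0\Big[\phi\Big(\frac{\theta-X_0}{\tau_*}\Big)-\phi\Big(\frac{\theta+X_0}{\tau_*}\Big)\Big]\Big\}\le\kappa_*\,.
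\]
Hence (S2) implies (S1).

Let $\hat x$ be the LASSO estimator, which minimizes $\frac12\|y-Ax\|_2^2+\lambda\|x\|_1$. By \cite{BM12}, for each $\lambda>0$ there is $\alpha$ such that the thresholds $\theta_t=\alpha\tau_t$ yield $\tau_t\to\tau_*$, $\lambda=\theta(1-\kappa_*)$, and $\lim_t\limsup_NN^{-1}\|x^t-\hat x\|_2^2=0$ almost surely. So (S2) holds \emph{for every $\lambda>0$}. By \eqref{eq:freeze} and the triangle inequality, the limits can be exchanged: almost surely,
\[
\lim_{N\to\infty}\limsup_{t\to\infty}\frac1N\|x^t-\hat x\|_2^2=0\,.
\]

\subsection{Multi-user detection}

Let $X_0$ be bounded and non-constant, and let $\eta_t(x)=\E\{X_0|X_0+\tau_tZ=x\}$. For uniform $X_0\in\{\pm1\}$ this is $\tanh(x/\tau_t^2)$. The derivative $\eta_t'$ is the posterior variance divided by $\tau_t^2\ge\sigma^2$, so it is uniformly bounded.

State evolution iterates $F(v)=\sigma^2+{\rm mmse}(v)/\delta$, where ${\rm mmse}(v)$ is the minimum mean square error in gaussian noise of variance $v$. This map is smooth, non-decreasing and bounded by $\tau_0^2$. Therefore $\tau_t^2$ decreases to its largest fixed point, and $F'(\tau_*^2)\le1$. Since $\Phi\ge F$ with equality at $\tau_*^2$, the two maps have the same derivative there. The identity ${\rm mmse}'(v)=v^{-2}\E\{{\rm Var}(X_0|X_0+\sqrt vZ)^2\}$ of \cite{GWSV11} shows that this derivative is $\kappa_*$.

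Both conditions thus hold unless $F'(\tau_*^2)=1$. In that case $\sigma^2$ is a critical value of $v\mapsto v-{\rm mmse}(v)/\delta$. By Sard's theorem, Theorem \ref{thm:main} applies for every $\delta$ and almost every $\sigma$.

\section{Proof}\label{sec:proof}

\subsection{The driven system: an informal description}

We condition on the first $T$ iterations, with $T$ large but fixed. The matrix is then an independent gaussian matrix plus a term of bounded rank. At each later step, this term and the Onsager coefficient act through finitely many scalars, which we call controls.

We first let the controls be arbitrary within a small compact set. The resulting system forgets its past. Its state is therefore approximated, at any time, by one of finitely many iterations of bounded length. This gives a limit theorem that is uniform over times and controls. Being uniform, it applies to the random controls produced by AMP. A deterministic induction then shows that these controls never leave the compact set.

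\subsection{A general result}\label{sec:general}

We treat rectangular and symmetric matrices together. The coordinates are divided into $\ell\in\{1,2\}$ blocks. `Block $t$' means block $t$ modulo $\ell$, and $t\sim t'$ means that $t=t'$ modulo $\ell$.
\begin{itemize}
\item If $\ell=2$, block $0$ has $N$ coordinates, block $1$ has $n$, and $G=\left(\begin{smallmatrix}0&A^*\\A&0\end{smallmatrix}\right)$.
\item If $\ell=1$, then $n=N$ and $G=(A+A^*)/\sqrt2$ is a GOE matrix.
\end{itemize}
Let $\mu_t$ be the limit of the size of block $t$ divided by $n$, and let $\mu=\mu_0+\dots+\mu_{\ell-1}$. A vector on one block is extended by zero. We write
\[
\<u\>=\frac1n\sum_iu_i\,,\qquad\<u,u'\>=\frac1n\sum_iu_iu'_i\,,\qquad\|u\|^2=\<u,u\>\,.
\]
Vectors on block $t$ will be described by random variables attached to that block. For these, $\<U\>=\mu_t\E U$, $\<U,U'\>=\<UU'\>$ and $\|U\|^2=\<U^2\>$. Variables on different blocks are orthogonal by convention.

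Each coordinate has a deterministic label $s_i$ in a closed set $\cS\subseteq\R^d$. Let $m^0=f_0(s)$ on block $0$, let $u^1=Gm^0$, and for $t\ge1$ let
\begin{equation}\label{eq:general}
m^t=f_t(u^t,s)\,,\qquad\lambda_t=\<f_t'(u^t,s)\>\,,\qquad u^{t+1}=Gm^t-\lambda_tm^{t-1}\,.
\end{equation}
The vectors $u^t,m^t$ live on block $t$. The function $f_t'$ is Borel and equals the derivative in the first argument wherever that exists. For $\ell=2$, this is the general recursion of \cite{BM11} with its half-steps numbered consecutively.

In the following assumptions, `almost every $(x,s)$' refers to the product of Lebesgue measure and the law of $S$ on the relevant block.
\begin{itemize}
\item[(A1)] On each block, the empirical distribution of the labels converges in $W_2$ to the law of a random variable $S$ (depending on the block).
\item[(A2)] Each $f_t$ is Lipschitz, and $\|f_0(S)\|>0$. For $t\ge1$ we have $|f_t'|\le L$ and $|f_t(0,s)|\le L(1+|s|)$, with $L$ independent of $t$. Also, $f_t'$ is continuous at almost every $(x,s)$, and $f_t(\,\cdot\,,S)$ is non-constant with positive probability.
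\item[(A3)] There are functions $\bar f_t=\bar f_{t+\ell}$, with the same properties as the $f_t$, $t\geq 1$, such that for almost every $(x,s)$
\[
f_t(x_t,s_t)-\bar f_t(x,s)\to0\,,\qquad f'_t(x_t,s_t)-\bar f'_t(x,s)\to0
\]
whenever $t\to\infty$ in a residue class and $(x_t,s_t)\to(x,s)$.
\end{itemize}
On each block, define centered jointly gaussian variables $Z_t$, independent of $S$, by
\[
M_0=f_0(S)\,,\qquad M_t=f_t(Z_t,S)\,,\qquad\E\{Z_{t+1}Z_{t'+1}\}=\<M_t,M_{t'}\>\quad(t\sim t')\,.
\]
Their variances obey $v_{t+1}=\Psi_t(v_t)$, where $\Psi_t(v)=\|f_t(\sqrt vZ,S)\|^2$. Define $\bar\Psi_t$ in the same way from $\bar f_t$.
\begin{itemize}
\item[(A4)] There are $\bar v_t=\bar v_{t+\ell}>0$ with $v_t-\bar v_t\to0$.
\item[(A5)] The point $\bar v_0$ is attracting for $\bar\Psi_{\ell-1}\circ\dots\circ\bar\Psi_0$. Moreover $\kappa_0\cdots\kappa_{\ell-1}<1$, where $\kappa_t=\|\bar f_t'(\sqrt{\bar v_t}Z,S)\|^2$.
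\end{itemize}

\begin{theorem}\label{thm:general}
Assume (A1)--(A5), and let $\hat p_t$ be the empirical distribution of $(u^t_i,m_i^t,s_i)$ on block $t$. For every $\ve>0$ there is $T$ such that, with overwhelming probability,
\[
\sup_{t\ge1}W_2\big(\hat p_t,{\rm Law}(Z_t,M_t,S)\big)\le\ve\,,\qquad
\sup_{t,t'\ge T,\ t\sim t'}\big(\|u^t-u^{t'}\|+\|m^t-m^{t'}\|\big)\le\ve\,.
\]
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:reduction}

We use the change of variables of \cite{BM11}. Take $\ell=2$, with labels $x_{0,i}$ on block $0$ and $w_i$ on block $1$. Set
\[
f_0(x)=-x\,,\qquad f_{2t+1}(u,w)=u-w\,,\qquad f_{2t+2}(u,x)=\eta_t(x-u)-x\,.
\]
Then \eqref{eq:general} is solved by
\[
m^{2t}=x^t-x_0\,,\quad u^{2t+1}=w-z^t\,,\quad m^{2t+1}=-z^t\,,\quad u^{2t+2}=x_0-x^t-A^*z^t\,.
\]
Assumptions (A1)--(A3) follow from those of Section \ref{sec:main}. We have $v_{2t+2}=\tau_t^2$ and $v_{2t+1}=\tau_t^2-\sigma^2$. The limit $\Phi(\tau_*^2)-\sigma^2$ of the latter is positive because $\eta$ is non-constant, so (A4) holds. Finally $\bar\Psi_1\circ\bar\Psi_0=\Phi$, $\kappa_0=\kappa_*$ and $\kappa_1=1$, which gives (A5).

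On laws with bounded second moments, the integral of a pseudo-Lipschitz function of order $2$ is Lipschitz with respect to $W_2$. Since $x^{t+1}=m^{2t+2}+x_0$, Theorem \ref{thm:general} yields \eqref{eq:main} and \eqref{eq:freeze}. The almost sure statement follows by Borel--Cantelli. \qed

\subsection{Definitions and notations}

From now on we usually omit the label, and write $f_t(u)$ or $f_t(U)$. For a centered variable $V$, let $\sd(V)=(\E V^2)^{1/2}$. For coefficient vectors, $|a|_1=\sum_j|a_j|$, and $\one_j$ is the $j$-th unit vector. A diagonal matrix $D$ is identified with its diagonal, so that $\|D\|$ and $\<D\>$ have the meaning given above. Operator norms are written $\|\cdot\|_\op$. Recall that $\|G\|_\op\le3\sqrt\mu$ w.o.p.

We write $a_n\simeq a$ if, for every $\zeta>0$, $|a_n-a|\le\zeta$ w.o.p. For a tuple of vectors, $(u,u',\dots)\Rightarrow(U,U',\dots)$ means that, on each block, the $W_2$ distance between the joint empirical distribution and the joint law is $\simeq0$. This relation is preserved by Lipschitz maps, and it implies $\<u,u'\>\simeq\<U,U'\>$.

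The \emph{slope} of $f_t$ between $u'$ and $u''$ (vectors or random variables) is
\[
D=\int_0^1f_t'\big(u'+x(u''-u')\big)\,{\rm d}x\,.
\]
It satisfies $f_t(u'')-f_t(u')=D(u''-u')$, and equals $f_t'(u')$ if $u'=u''$.

When $\ell=2$ and $a>0$, we may replace $f_t$ by $af_t$ for even $t$, and $f_t(x)$ by $f_t(x/a)$ for odd $t$. This only rescales the iterates, and it changes $(\kappa_0,\kappa_1)$ into $(a^2\kappa_0,\kappa_1/a^2)$. Under (A5) we can therefore fix $\kappa$ with
\[
\kappa_t<\kappa<1\qquad\text{for all }t\,.
\]
Given $T\ge2$ and $t\ge T$, let $r(t)$ be the largest integer $r\le T$ with $r\sim t$. The \emph{reference} vectors and variables are
\[
\bar u^t=u^{r(t)}\,,\qquad\bar m^t=m^{r(t)}\,,\qquad\bar Z_t=Z_{r(t)}\,,\qquad\bar M_t=M_{r(t)}\,.
\]

\subsection{Main technical lemma}

\begin{lemma}\label{lem:main}
Assume (A1)--(A5). There is a constant $C$ such that, for every small enough $\ve>0$ and every large enough $T$ (depending on $\ve$), with overwhelming probability
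\[
\|u^t-\bar u^t\|+\|m^t-\bar m^t\|\le C\ve\qquad\text{for all }t>T\,.
\]
\end{lemma}

\subsubsection{Proof of Theorem \ref{thm:general}}

The second claim follows from Lemma \ref{lem:main} and the triangle inequality. For the first, Lemma \ref{lem:limit}$(a)$ below covers the times $t\le T$. For $t>T$, Lemma \ref{lem:main} gives $W_2(\hat p_t,\hat p_{r(t)})\le C\ve$. Lemma \ref{lem:limit}$(c)$ gives the same bound for the two limit laws when $T$ is large. \qed

\subsection{Useful probability facts}

The first fact is the conditioning lemma of \cite{Bol14,BM11}. We denote by $G'$ a copy of $G$ independent of everything else.

\begin{lemma}\label{lem:cond}
Let $\chi$ be independent of $G$. Let $q^0,\dots,q^k$ each live on one block, with $q^j$ a measurable function of $\chi,Gq^0,\dots,Gq^{j-1}$. Let $P$ be the orthogonal projector onto their span, and $P^\perp=I-P$. Given $\chi,Gq^0,\dots,Gq^k$, the matrix $P^\perp GP^\perp$ has the same law as $P^\perp G'P^\perp$.
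\end{lemma}

The next three lemmas are proved in Appendix \ref{app:prob}. The first is state evolution for a fixed number of steps with memory (cf.\ \cite{JM13,CMW20}), in the form that we need.

\begin{lemma}\label{lem:finite}
Let $\chi\Rightarrow{\mathcal X}$ be a tuple of vectors independent of $G$. Let $q^0,\dots,q^k$ each live on one block. Suppose that $q^j$ is obtained by applying a fixed Lipschitz function, coordinate by coordinate, to $\chi,Gq^0,\dots,Gq^{j-1}$. Then, jointly in $j$ and with $\chi$,
\[
q^j\Rightarrow Q_j\,,\qquad Gq^j\Rightarrow\Xi_j+\sum_{i<j}b_{j,i}Q_i\,.
\]
Here $Q_j$ is the same Lipschitz function of the earlier limits. On each block the $\Xi_j$ are centered, jointly gaussian and independent of ${\mathcal X}$, with $\E\{\Xi_i\Xi_j\}=\<Q_i,Q_j\>$. The sum involves the $Q_i$ on the block of $Gq^j$, and its coefficients are any solution of
\begin{equation}\label{eq:regression}
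\<Q_j,\Xi_l\>=\sum_{i<j}b_{j,i}\<Q_i,Q_l\>\qquad\text{for all }l<j\,.
\end{equation}
\end{lemma}

Let $\bar\pi_t$ be the law of $(\sqrt{\bar v_t}Z,S)$. In the next lemma, $S$ has the limit law on block $t$, whereas $S'\in\cS$ and the law $\pi'$ on $\R\times\cS$ are arbitrary.

\begin{lemma}\label{lem:cont}
Assume (A1)--(A4). For every $\zeta>0$ there are $\zeta'>0$ and $t_1$, depending also on $B$ in (a) and on $\pi$ in (c), such that the following hold.
\begin{itemize}
\item[(a)] Let $t\ge1$. Let $\pi$ be the law of a pair $(U,S)$ such that $\E U^2\le B$ and $U$ has conditional density at most $B$ given $S$. If $W_2(\pi,\pi')\le\zeta'$, then $|\int f_t'\,{\rm d}\pi-\int f_t'\,{\rm d}\pi'|\le\zeta$.
\item[(b)] Let $t\ge t_1$ and $W_2({\rm Law}(U,S'),\bar\pi_t)\le\zeta'$. Let $U',U''$ be within $\zeta'$ of $U$ in $L^2$. Then the slope of $f_t(\,\cdot\,,S')$ between $U'$ and $U''$ is within $\zeta$ of $\bar f_t'(U,S')$ in $L^2$. The law of $\bar f_t'(U,S')$ is within $\zeta$, in $W_2$, of the law of $\bar f_t'$ under $\bar\pi_t$.
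\item[(c)] Let $\pi$ be the law of a pair $(U,S)$ with $\E U^2<\infty$. If $t\ge t_1$ and $W_2(\pi,\pi')\le\zeta'$, then $\int(f_t-\bar f_t)^2{\rm d}\pi'\le\zeta^2$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:limit}
Part (a) below requires only (A1) and (A2). The other parts assume (A1)--(A5).
\begin{itemize}
\item[(a)] For each fixed $t\ge1$, $(s,u^1,\dots,u^t)\Rightarrow(S,Z_1,\dots,Z_t)$ and $\lambda_t\simeq\<f_t'(Z_t)\>$. The variables $M_0,\dots,M_t$ are linearly independent.
\item[(b)] For every $\zeta>0$ there are $\zeta'>0$ and $t_1$ with the following property. Let $t\sim t'$ be at least $t_1$. Let $(V,V')$ be a centered gaussian pair, independent of $S$, with variances within $\zeta'$ of $\bar v_t$. Then
$\|f_t(V)-f_{t'}(V')\|\le\sqrt\kappa\,\sd(V-V')+\zeta$.
\item[(c)] $\sd(Z_t-Z_{t'})\to0$ and $\|M_t-M_{t'}\|\to0$ as $t,t'\to\infty$ with $t\sim t'$.
\item[(d)] For every $\zeta>0$ there are $\zeta'>0$ and $t_1$ with the following property. Let $t_0\ge t_1$, and let $\tilde v_{t_0},\dots,\tilde v_{t}\ge0$ satisfy $\tilde v_{t_0}=v_{t_0}$ and $|\tilde v_{j+1}-\Psi_j(\tilde v_j)|\le\zeta'$ for $j<t$. Then $|\tilde v_j-\bar v_j|\le\zeta$ for all $j\le t$.
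\end{itemize}
\end{lemma}

\subsubsection{A linear stability estimate}

The next lemma expresses the loss of memory. It is proved in Appendix \ref{app:linear}. Note that $D_j$, $\lambda_j$ and all the vectors in its statement may depend on $G$.

\begin{lemma}\label{lem:linear}
There are $\ve_0,c_0>0$, $\rho\in(0,1)$ and $C_0$, depending only on $L$, $\kappa$ and the $\mu_j$, such that the following holds for all large $n$. Let $\bar D_j=\bar D_{j+\ell}$ be any deterministic diagonal matrices on block $j$, with entries in $[-L,L]$ and $\|\bar D_j\|^2\le\kappa$. With probability at least $1-e^{-c_0n}$, every solution of
\[
x^{j+1}=D_{j+1}(Gx^j-\lambda_jx^{j-1})+g^{j+1}\,,\qquad t_0\le j<t\,,
\]
satisfies
\[
\|x^t\|\le C_0\rho^{t-t_0}\big(\|x^{t_0}\|+\|x^{t_0-1}\|\big)+C_0\max_{t_0<j\le t}\|g^j\|\,.
\]
This holds simultaneously for all $t_0<t$, all vectors $x^j,g^j$ on block $j$, all diagonal $D_j$ on block $j$ with entries in $[-L,L]$ and $\|D_j-\bar D_j\|\le\ve_0$, and all scalars with $|\lambda_j-\<\bar D_j\>|\le\ve_0$.
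\end{lemma}

\subsection{Conditional distributions}

Fix $T$, and call $\chi=(s,u^1,\dots,u^{T+1})$ the \emph{history}. It determines $m^l$ and $Gm^l$ for $l\le T$. For $a=(a_0,\dots,a_T)$ supported on one residue class, set
\[
m[a]=\sum_la_lm^l\,,\quad u[a]=\sum_la_lu^{l+1}\,,\quad M[a]=\sum_la_lM_l\,,\quad Z[a]=\sum_la_lZ_{l+1}\,.
\]
Note that $\sd(Z[a])=\|M[a]\|$. By Lemma \ref{lem:limit}$(a)$, the Gram matrices converge to non-singular limits. Hence w.o.p., for all such $a$,
\begin{equation}\label{eq:gram}
\tfrac12\|M[a]\|\le\|m[a]\|\le2\|M[a]\|\,,\qquad\|u[a]\|\le2\sqrt\mu\,\|M[a]\|\,.
\end{equation}
Let $P$ project onto the span of $m^0,\dots,m^T$, and put
\[
\tG=P^\perp GP^\perp+(G'-P^\perp G'P^\perp)\,.
\]
For $t\ge T$ write $m^t=m[\alpha_t]+q^t$, with $q^t=P^\perp m^t$. Thus $\alpha_T=\one_T$ and $q^T=0$. Set $e_{T+1}=0$, and for $t>T$ define $e_{t+1}$ by
\begin{equation}\label{eq:e}
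m[e_{t+1}]=\sum_{l=1}^T\alpha_{t,l}\lambda_lm^{l-1}+P(G-\tG)q^t-\lambda_tm[\alpha_{t-1}]\,.
\end{equation}
Both $\alpha_t$ and $e_t$ are supported on the indices $l\sim t$.

\begin{lemma}\label{lem:driven}
The matrix $\tG$ is distributed as $G$ and is independent of the history. With $h^{T+1}=0$, we have for all $t>T$
\begin{equation}\label{eq:driven}
\begin{aligned}
u^t&=h^t+u[\alpha_{t-1}]+m[e_t]\,,&\qquad m^t&=f_t(u^t)\,,\\
q^t&=m^t-m[\alpha_t]\,,& h^{t+1}&=\tG q^t-\lambda_tq^{t-1}\,.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Given the history, $P^\perp G'P^\perp$ and $G'-P^\perp G'P^\perp$ are orthogonal components of an isotropic gaussian, hence independent. The first claim now follows from Lemma \ref{lem:cond}. For the second, note that
\[
Gm[\alpha_t]=u[\alpha_t]+\sum_{l=1}^T\alpha_{t,l}\lambda_lm^{l-1}\,,\qquad Gq^t=\tG q^t+P(G-\tG)q^t\,,
\]
and substitute in \eqref{eq:general}.
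\end{proof}

\subsection{Proof of Lemma \ref{lem:main}}

Below, $C$ denotes constants that do not depend on $\ve$ or $T$, and $C_T$ denotes constants that may depend on both. Neither depends on $n$, on the time, or on the small parameters introduced later.

Put $\bar D_t=\bar f_t'(\bar u^t)$ and $\bar\lambda_t=\<\bar f_t'(\sqrt{\bar v_t}Z)\>$. By Lemmas \ref{lem:cont}$(b)$ and \ref{lem:limit}$(a)$, there is a radius $\varrho>0$, \emph{independent of $T$}, with the following property. For $T$ large, w.o.p., for all $t>T$, the slope $D$ of $f_t$ between any two vectors within $\varrho$ of $\bar u^t$ satisfies
\begin{equation}\label{eq:slope}
\|D-\bar D_t\|\le\ve_0\,,\qquad\|D\|^2,\ \|\bar D_t\|^2\le\kappa\,,\qquad|\<D\>-\bar\lambda_t|,\ |\<\bar D_t\>-\bar\lambda_t|\le\ve_0/2\,.
\end{equation}
Likewise, $\|f_t'(U)\|^2\le\kappa$ for any random variable $U$ within $\varrho$ of $\bar Z_t$. The matrices $\bar D_t$ are functions of the history. Hence the conclusion of Lemma \ref{lem:linear} holds w.o.p.\ for $\tG$ and these matrices.

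We now regard \eqref{eq:driven} as a system driven by an \emph{arbitrary} sequence of controls $\theta=(\lambda_t,\alpha_t,e_t)_{t>T}$, with $\alpha_t,e_t$ supported on $l\sim t$. We keep the initial conditions $\alpha_T=\one_T$, $q^T=0$, $h^{T+1}=0$, and denote the solution by $u^t_\theta,m^t_\theta,q^t_\theta,h^t_\theta$. The controls are \emph{admissible} if
\[
|\lambda_t-\bar\lambda_t|\le\ve_0/2\,,\qquad\|M[\alpha_t]-\bar M_t\|\le\ve\,,\qquad\|M[e_t]\|\le\ve\,.
\]
Each of these conditions defines a non-empty compact set that depends only on $t$ modulo $\ell$. Any admissible initial segment can be completed to an admissible sequence. Thus Steps 1 and 2 apply to a vector as soon as the controls that enter its definition are admissible.

\subsubsection{Step 1: Admissible controls keep the system near the reference}

We claim that, for $\ve$ small and $T$ large, w.o.p., for all admissible $\theta$ and all $t>T$,
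\begin{equation}\label{eq:apriori}
\|q_\theta^t\|+\|h_\theta^t\|+\|u_\theta^t-\bar u^t\|+\|m_\theta^t-\bar m^t\|\le C\ve\le\varrho\,.
\end{equation}
For $T$ large, Lemma \ref{lem:limit}$(a)$, $(c)$ and Lemma \ref{lem:cont}$(c)$ with $\pi=\bar\pi_t$ give, w.o.p.\ for all $t>T$,
\[
\|u^{r(t-1)+1}-\bar u^t\|\le\ve\,,\qquad\|f_t(\bar u^t)-\bar m^t\|\le\ve\,.
\]
Let $o^t=u[\alpha_{t-1}]+m[e_t]$ and $g^t=f_t(o^t)-m[\alpha_t]$. By admissibility and \eqref{eq:gram}, both $\|o^t-\bar u^t\|$ and $\|g^t\|$ are at most $C'\ve$, with $C'$ independent of $\ve$ and $T$. If $D_t$ is the slope of $f_t$ between $o^t$ and $o^t+h^t_\theta$, then
\[
q_\theta^t=D_t(\tG q_\theta^{t-1}-\lambda_{t-1}q_\theta^{t-2})+g^t\,,\qquad q_\theta^T=q_\theta^{T-1}=0\,.
\]
Suppose that $\|q^j_\theta\|\le C_0C'\ve$ for all $j<t$. Then $\|h^j_\theta\|\le C\ve$ for $j\le t$. For small $\ve$, the slopes $D_j$ with $j\le t$ therefore satisfy \eqref{eq:slope}. Lemma \ref{lem:linear} gives $\|q^t_\theta\|\le C_0C'\ve$. This closes the induction, and \eqref{eq:apriori} follows.

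The same proof applies, with a larger $C$, if the system starts from rest at a later time and a vector of norm at most $\ve$ is added to each $m^t_\theta$.

\subsubsection{Step 2: A limit theorem uniform in the controls}

For a deterministic admissible $\theta$ and a fixed $t$, Lemma \ref{lem:finite} applies to $\tG$ and $\chi$. Hence the empirical distribution $\hat\nu_{\theta,t}$ of $(\chi,h^t_\theta,m^t_\theta)$ on block $t$ has a deterministic limit $\nu_{\theta,t}$. We claim that, for every $\zeta_0>0$, w.o.p.,
\begin{equation}\label{eq:uniform}
W_2(\hat\nu_{\theta,t},\nu_{\theta,t})\le\zeta_0\qquad\text{for all admissible $\theta$ and all $t>T$}\,.
\end{equation}

Fix a large integer $K$ and a small $\zeta_1\le\ve$. Choose finite $\zeta_1$-nets of the admissible sets. To $(\theta,t)$ we associate a \emph{short run}, marked by tildes. It follows \eqref{eq:driven} at the times $t-K<j\le t$, with three changes:
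\begin{itemize}
\item it starts from rest, that is, $\tilde q^j=0$ for $j\le t-K$;
\item the controls are rounded to the nets;
\item $f_j$ is replaced by $\bar f_j$.
\end{itemize}
Up to a shift of time by a multiple of $\ell$, there are only finitely many short runs. Lemma \ref{lem:finite} applies to each of them. By Lemma \ref{lem:cont}$(c)$, there is $t_1>T$ such that w.o.p.\ $\|f_j(\tilde u^j)-\bar f_j(\tilde u^j)\|\le\zeta_1$ in all short runs with $t-K\ge t_1$. By the last remark of Step 1, these runs also satisfy \eqref{eq:apriori}.

For such $t$, let $x^j=q^j_\theta-\tilde q^j$, and let $D_j$ be the slope of $f_j$ between $\tilde u^j$ and $u^j_\theta$. These slopes satisfy \eqref{eq:slope}. Subtracting the two recursions gives
\[
x^{j+1}=D_{j+1}(\tG x^j-\lambda_jx^{j-1})+g^{j+1}\,,\qquad\|g^{j+1}\|\le C_T\zeta_1\,,\qquad t-K\le j<t\,.
\]
The initial values are bounded by \eqref{eq:apriori}. Lemma \ref{lem:linear} bounds $x^{t-1}$ and $x^{t-2}$, whence
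\begin{equation}\label{eq:short}
\|h^t_\theta-\tilde h^t\|+\|m^t_\theta-\tilde m^t\|\le C\rho^K+C_T\zeta_1\,.
\end{equation}
For the finitely many times $t<t_1+K$, we use instead the full run from time $T+1$, with the functions $f_j$ and rounded controls. The same argument gives \eqref{eq:short}.

We have assigned to each $(\theta,t)$, deterministically, a member of a finite family of runs. The bound \eqref{eq:short} holds w.o.p.\ for all $(\theta,t)$ at once. Letting $n\to\infty$ with $(\theta,t)$ fixed shows that the limit law of the assigned run is within $C\rho^K+C_T\zeta_1$ of $\nu_{\theta,t}$. Also, w.o.p.\ each member of the finite family has empirical distribution within $\zeta_1$ of its limit. The triangle inequality gives \eqref{eq:uniform}, for $K$ large and $\zeta_1$ small.

\subsubsection{Step 3: The memory terms stay small}\label{sec:step3}

Choose $\ve'>0$ with $L\sqrt\mu\,\ve'\le\ve/4$ and $4\ve'\le\min_t\sqrt{\bar v_t}$. The parameters are fixed in the order
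\[
\ve\,,\quad\ve'\,,\quad T\,,\quad\gamma\,,\quad\zeta\,,\quad\zeta_0\,,
\]
with $T$ large and $1\ge\gamma\ge\zeta\ge\zeta_0$ small, each depending on the previous ones. We write $O(\zeta)$ for a quantity bounded by $C_T\zeta$.

We work on the event on which \eqref{eq:gram}, \eqref{eq:slope}, \eqref{eq:apriori} and \eqref{eq:uniform} hold, and on which $\lambda_l$ and $\<m^l,m^r\>$ are within $\zeta$ of their limits for $l,r\le T$. This event has overwhelming probability. \emph{From now on $\theta$ is the sequence of controls produced by AMP} in Lemma \ref{lem:driven}. By \eqref{eq:apriori}, it suffices to prove that it is admissible. The rest of the argument is deterministic: $\theta$ is a fixed sequence of numbers, and expectations refer only to the limit variables built from it.

As long as the controls are admissible, let $U_t,Q_t,H_t$ be the limit variables of the driven system. Let $\Xi_t$ be the gaussian variable associated with $\tG q^t$ in Lemma \ref{lem:finite}, with $\Xi_T=Q_T=0$. The $\Xi$'s are independent of $(S,Z_1,\dots,Z_{T+1})$, and
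\[
U_t=H_t+Z[\alpha_{t-1}]+M[e_t]\,,\qquad Q_t=f_t(U_t)-M[\alpha_t]\,.
\]
These variables inherit the bounds \eqref{eq:apriori}. Define the gaussian part of $U_t$ by
\[
V_t=\Xi_{t-1}+Z[\alpha_{t-1}]\,.
\]
Set $F_t=f_t'(U_t)$ for $t>T$, and $F_l=f_l'(Z_l)$ for $1\le l\le T$. Then $\|F_t\|^2\le\kappa$ for $t>T$.

Let $\cH_t$ be the following property.
\begin{itemize}
\item[$(a)$] The controls at all times $T<j<t$ are admissible.
\item[$(b)$] $H_t=\Xi_{t-1}+\sum_{T\le i<t,\ i\sim t}c_{t,i}Q_i$ and $|c_t|_1+|e_t|_1\le\gamma$. Here $c_{T+1}=0$, and the later $c_t$ are given by \eqref{eq:response} below.
\item[$(c)$] $\sd(V_t-\bar Z_t)\le\ve'$.
\end{itemize}
Since $V_{T+1}=Z_{T+1}$, property $\cH_{T+1}$ holds for large $T$ by Lemma \ref{lem:limit}$(c)$. Assume $\cH_j$ for $T<j\le t$. We will prove $\cH_{t+1}$. In what follows $j$ ranges over $T<j\le t$. By $(b)$,
\begin{equation}\label{eq:UV}
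U_j-V_j=\sum_ic_{j,i}Q_i+M[e_j]\,,\qquad\|U_j-V_j\|\le C_T(|c_j|_1+|e_j|_1)\,.
\end{equation}

\paragraph{Admissibility at time $t$.}
The control $e_t$ is admissible because $\gamma$ is small. So \eqref{eq:apriori} applies to $u^t$, and $\lambda_t=\<f_t'(u^t)\>$ is admissible by \eqref{eq:slope}. Next, \eqref{eq:uniform}, \eqref{eq:UV} and $(c)$ give
\[
\|m^t-\bar m^t\|\le\|f_t(U_t)-\bar M_t\|+O(\zeta)\le L\sqrt\mu\,\ve'+\|f_t(\bar Z_t)-\bar M_t\|+C_T\gamma\le\ve/2\,.
\]
The middle term is small for large $T$ by Lemma \ref{lem:limit}$(b)$. By \eqref{eq:gram},
$\|M[\alpha_t]-\bar M_t\|\le2\|P(m^t-\bar m^t)\|\le\ve$. This proves $\cH_{t+1}(a)$.

\paragraph{The Onsager coefficient.}
On each block, write the finitely many gaussian variables in use as linear forms in a standard gaussian vector $\Gamma$, independent of $S$. Let $\Lambda_j$ be the Lipschitz constant of $Q_j$ as a function of $\Gamma$, uniformly in $S$. By \eqref{eq:UV},
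\[
\Lambda_j\le L\gamma\max_{i<j}\Lambda_i+C_T\,.
\]
For $L\gamma\le1/2$ this gives $\Lambda_j\le C_T$. Hence $U_j-V_j$ is $C_T\gamma$-Lipschitz in $\Gamma$.

By $(c)$, $\sd(V_j)\ge\sqrt{\bar v_j}/2$. For small $\gamma$, the variable $U_j$ therefore increases at rate at least $\sqrt{\bar v_j}/4$ in the direction of the constant vector $\nabla V_j$, where $\nabla$ is the gradient in $\Gamma$. Conditioning on $S$ and on the orthogonal components of $\Gamma$, we see that $U_j$ has conditional density at most $4/\sqrt{2\pi\bar v_j}$ given $S$. For $\zeta_0$ small enough, \eqref{eq:uniform} and Lemma \ref{lem:cont}$(a)$ then yield
\begin{equation}\label{eq:onsager}
|\lambda_j-\<F_j\>|\le\zeta\,.
\end{equation}
The density bound also shows that $f_j$ is almost surely differentiable at $U_j$. Thus the chain rule holds:
\begin{equation}\label{eq:chain}
\nabla Q_j=F_j\Big(\nabla V_j+\sum_ic_{j,i}\nabla Q_i+\sum_{l=1}^Te_{j,l}F_l\nabla Z_l\Big)-\sum_{l=1}^T\alpha_{j,l}F_l\nabla Z_l\,.
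\end{equation}

\paragraph{The coefficients $c_j$.}
Define random coefficient vectors $R_j$, with $R_T=0$, and deterministic ones $c_{j+1}$, by
\begin{equation}\label{eq:response}
R_j=F_j\Big(\one_{j-1}+\sum_ic_{j,i}R_i\Big)\,,\qquad c_{j+1}=\<R_j\>-\lambda_j\one_{j-1}\,.
\end{equation}
By \eqref{eq:chain} and induction, $\nabla Q_j-\sum_iR_{j,i}\nabla\Xi_i$ lies in the span of the $\nabla Z_l$. This span is orthogonal to all the $\nabla\Xi_l$. Gaussian integration by parts gives
\[
\<Q_j,\Xi_l\>=\<\nabla Q_j\cdot\nabla\Xi_l\>=\sum_i\<R_{j,i}\>\<Q_i,Q_l\>\,.
\]
This is \eqref{eq:regression}. Hence $H_{j+1}=\Xi_j+\sum_ic_{j+1,i}Q_i$, as required in $(b)$.

Since $L\gamma\le1/2$, induction in \eqref{eq:response} gives $|R_j|_1\le(1+2L\gamma)|F_j|\le2L$. By Cauchy--Schwarz, $\<|F_jF_i|\>\le\kappa$ for $i>T$. Together with \eqref{eq:onsager}, this yields
\[
|c_{j+1}|_1\le\zeta+(1+2L\gamma)\kappa\,|c_j|_1\,.
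\]
Take $\gamma$ so small that $(1+2L\gamma)\kappa\le(1+\kappa)/2$. Since $c_{T+1}=0$, we obtain
\begin{equation}\label{eq:cbound}
|c_{j+1}|_1\le\frac{2\zeta}{1-\kappa}\,.
\end{equation}

\paragraph{The coefficients $e_j$.}
Take the scalar product of \eqref{eq:e} with $m^r$, $r\le T$. The matrix $G$ is symmetric, and $q^j,q^{j-1}$ are orthogonal to $m^0,\dots,m^T$. This gives the exact identity
\begin{equation}\label{eq:recip}
\<m[e_{j+1}],m^r\>=\sum_{l=1}^T\alpha_{j,l}\lambda_l\<m^{l-1},m^r\>+\<q^j,u^{r+1}\>-\<h^{j+1},m^r\>-\lambda_j\<m[\alpha_{j-1}],m^r\>\,.
\end{equation}
The right side involves only controls already known to be admissible. In particular $|e_{j+1}|_1\le C_T$. By \eqref{eq:uniform}, each scalar product can be replaced by its limit with an error $O(\zeta)$.

Since $\Xi_j$ is centered and independent of $M_r$, \eqref{eq:cbound} gives $\<H_{j+1},M_r\>=O(\zeta)$. Next we integrate by parts using \eqref{eq:chain}, the bounds $|\nabla Q_i|\le C_T$ and \eqref{eq:cbound}, and the identity $\nabla Z_l\cdot\nabla Z_{r+1}=\<M_{l-1},M_r\>$. The result is
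\[
\<Q_j,Z_{r+1}\>=\<F_j\>\<M[\alpha_{j-1}],M_r\>+\sum_{l=1}^T\big(e_{j,l}\<F_jF_l\>-\alpha_{j,l}\<F_l\>\big)\<M_{l-1},M_r\>+O(\zeta)\,.
\]
Substitute this in \eqref{eq:recip}. The terms in $\alpha_j$ cancel up to $O(\zeta)$ because $|\lambda_l-\<F_l\>|\le\zeta$ for $l\le T$. The terms in $\alpha_{j-1}$ cancel in the same way by \eqref{eq:onsager}. We are left with
\[
\Big\<M[e_{j+1}]-\sum_{l=1}^Te_{j,l}\<F_jF_l\>M_{l-1}\,,\,M_r\Big\>=O(\zeta)\qquad\text{for all }r\le T\,.
\]
The variables $M_0,\dots,M_T$ are linearly independent. Therefore
\[
|e_{j+1,T}|\le C_T\zeta\,,\qquad|e_{j+1,l-1}|\le\mu L^2|e_{j,l}|+C_T\zeta\quad(1\le l\le T)\,.
\]
An error thus moves down one index per step, and disappears after at most $T+1$ steps. Since $e_{T+1}=0$, downward induction on $l$ gives $|e_{j+1}|_1=O(\zeta)$, uniformly in $j$. Together with \eqref{eq:cbound}, this proves $\cH_{t+1}(b)$ for small $\zeta$. By \eqref{eq:UV}, it also gives
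\begin{equation}\label{eq:gauss}
\|U_j-V_j\|=O(\zeta)\,.
\end{equation}

\subsubsection{Step 4: The gaussian part follows state evolution}

Since $q^j$ is orthogonal to $m^0,\dots,m^T$, \eqref{eq:uniform} gives $\<Q_j,M_r\>=O(\zeta)$ for $r\le T$. Let $a=0$ or $a=\one_{r(j)}$. Using the independence of $\Xi_j$ from the $Z$'s, and then \eqref{eq:gauss}, we get
\begin{align}
\E\{(V_{j+1}-Z[a])^2\}&=\|Q_j\|^2+\|M[\alpha_j-a]\|^2\nonumber\\
&=\|f_j(U_j)-M[a]\|^2+O(\zeta)=\|f_j(V_j)-M[a]\|^2+O(\zeta)\,.\label{eq:closed}
\end{align}
Take $a=0$, and let $\tilde v_j=\E V_j^2$. Then $\tilde v_{j+1}=\Psi_j(\tilde v_j)+O(\zeta)$ and $\tilde v_{T+1}=v_{T+1}$. By Lemma \ref{lem:limit}$(d)$, $|\tilde v_t-\bar v_t|$ is below any prescribed tolerance if $T$ is large and then $\zeta$ is small, uniformly in $t$. We prescribe the tolerance so that Lemma \ref{lem:limit}$(b)$ applies to $(V_t,\bar Z_t)$ with error $(1-\sqrt\kappa)\ve'/3$.

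Now take $j=t$ and $a=\one_{r(t)}$ in \eqref{eq:closed}. Since $\bar M_t=f_{r(t)}(\bar Z_t)$, we obtain
\[
\sd(V_{t+1}-\bar Z_{t+1})\le\sqrt\kappa\,\ve'+\frac{(1-\sqrt\kappa)\ve'}3+\sd(Z_{r(t)+1}-\bar Z_{t+1})+C_T\sqrt\zeta\,.
\]
The third term is at most $(1-\sqrt\kappa)\ve'/3$ for large $T$, by Lemma \ref{lem:limit}$(c)$. So is the fourth for small $\zeta$. This proves $\cH_{t+1}(c)$.

None of the conditions imposed on $T,\gamma,\zeta,\zeta_0$ involves $t$. Hence $\cH_t$ holds for all $t>T$, the controls are admissible, and \eqref{eq:apriori} proves Lemma \ref{lem:main}. \qed

\subsection{Proof of Corollary \ref{cor:exact}}\label{sec:corproof}

Put $\omega=R(\alpha)/\delta<1$. The risk $\E\{[\eta(b+Z;\alpha)-b]^2\}$ is positive, has derivative $2b\,\prob\{|b+Z|\le\alpha\}$ in $b$, and tends to $1+\alpha^2$ as $|b|\to\infty$. Taking $b=X_0/\tau_t$ gives $0<\tau_{t+1}^2\le\omega\tau_t^2$. Thus $\tau_t\to0$, and $\tau_{t+1}^2/\tau_t^2\to\omega$ by dominated convergence.

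Divide the four vectors $m^{2t},u^{2t+1},m^{2t+1},u^{2t+2}$ of Section \ref{sec:reduction} by $\tau_t$. The rescaled vectors solve \eqref{eq:general} with
\[
f_0(x)=-\frac{x}{\tau_0}\,,\qquad f_{2t+1}(u)=u\,,\qquad f_{2t+2}(u,x)=-\frac{\tau_t}{\tau_{t+1}}\Big(u+\Big[\frac x{\tau_t}-u\Big]_\alpha\Big)\,,
\]
where $[\,\cdot\,]_\alpha$ is the projection onto $[-\alpha,\alpha]$. All the variances $v_t$ equal $1$.

On block $0$ use the labels $(x_{0,i},{\rm sign}\,x_{0,i})$, which lie in the closed set
\[
\cS=\{(x,\varsigma):\ \varsigma\in\{0,\pm1\},\ x=\varsigma|x|\}\,.
\]
On block $1$ use the label $(0,0)$. By the assumption on the number of non-zero entries, (A1) holds with $S=(X_0,{\rm sign}\,X_0)$ on block $0$. Assumption (A2) is clear. Assumption (A3) holds with $\bar f_1(u)=u$ and
\[
\bar f_0(u,x,\varsigma)=-\omega^{-1/2}\times\begin{cases}u+\alpha\varsigma&\text{if }\varsigma\ne0\,,\\ \eta(u;\alpha)&\text{if }\varsigma=0\,.\end{cases}
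\]
Indeed, the required convergence takes place if $x\ne0$, and also if $\varsigma=0$ and $|u|\ne\alpha$.

We have $\bar\Psi_1\circ\bar\Psi_0(v)=vR(\alpha/\sqrt v)/R(\alpha)$ and $\kappa_1=1$. Using $\E\{|Z|(|Z|-\alpha)_+\}=\prob\{|Z|>\alpha\}$, the derivative of this map at $v=1$ is
\[
1-\frac{\alpha R'(\alpha)}{2R(\alpha)}=\frac{\xi+(1-\xi)\prob\{|Z|>\alpha\}}{R(\alpha)}=\kappa_0\,.
\]
It lies in $(0,1)$ because $R'(\alpha)>0$. So (A5) holds. Theorem \ref{thm:general} shows that $\|m^{2t}\|^2=\|x^t-x_0\|_2^2/(n\tau_t^2)$ is w.o.p.\ arbitrarily close to $1$, uniformly in $t\ge1$. The case $t=0$ follows from (A1). \qed

\section{Symmetric case}\label{sec:sym}

For $\ell=1$, Theorem \ref{thm:general} applies to the symmetric iteration of \cite{BM11}. We spell out the case of the TAP iteration for the Sherrington--Kirkpatrick model \cite{Bol14}, with the empirical Onsager coefficient.

\begin{theorem}
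Let $\beta>0$, $h\ne0$ and $f(x)=\tanh(\beta x+h)$. Let $q$ solve $q=\E\{f(\sqrt qZ)^2\}$, and assume
\[
\beta^2\,\E\{\cosh^{-4}(\beta\sqrt qZ+h)\}<1\,.
\]
Run \eqref{eq:general} with $\ell=1$, $m^0=(\sqrt q,\dots,\sqrt q)$ and $f_t=f$ for $t\ge1$. Then, for every $\psi:\R\to\R$ pseudo-Lipschitz of order $2$, almost surely
\[
\lim_{N\to\infty}\ \sup_{t\ge1}\Big|\frac1N\sum_{i=1}^N\psi(u_i^t)-\E\,\psi(\sqrt qZ)\Big|=0\,.
\]
\end{theorem}
\begin{proof}
Here $v_t=q>0$ for all $t$, and the hypothesis says that $\kappa_0<1$. Since $ff''\le0$, we have $\bar\Psi_0'(q)=\E\{(f'^2+ff'')(\sqrt qZ)\}\le\kappa_0$. As in \eqref{eq:half}, $\bar\Psi_0'(q)\ge-1/2$. Hence $q$ is attracting, and Theorem \ref{thm:general} applies.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:linear}}\label{app:linear}

We use a special case of the strong asymptotic freeness of GOE and deterministic matrices, proved in \cite{FSW21} following \cite{Mal12}.

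\begin{theorem}[\cite{FSW21}]\label{thm:strong}
Let $Y$ be a $k\times k$ GOE matrix with off-diagonal variance $1/k$. Let $(J_b)$ be finitely many deterministic diagonal projections that sum to the identity, with $k^{-1}{\rm Tr}J_b$ converging to positive limits. Then, almost surely as $k\to\infty$, the normalized trace and the operator norm of any polynomial in $Y,(J_b)$ converge to those of the same polynomial in ${\sf y},({\sf j}_b)$. Here the ${\sf j}_b$ are projections that sum to the identity and have the limiting traces, and ${\sf y}$ is a standard semicircular element free from them, in a $C^*$-algebra with a faithful trace.
\end{theorem}

\paragraph{Reduction.}
Round the entries of $\bar D_j$ towards zero, to a finite grid so fine that $\bar D_j$ and $\<\bar D_j\>$ change by at most $\ve_0$. Call a set of coordinates a \emph{class} if it consists of all those in one block with one rounded value. If the lemma failed for infinitely many $n$, it would fail along a subsequence on which the proportions of all classes converge. We argue along such a subsequence, and merge classes of vanishing proportion into others.

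It is thus enough to treat the following situation. The $\bar D_j$ are fixed linear combinations of class projections $J_b$ as in Theorem \ref{thm:strong}, and $\lim\|\bar D_j\|^2\le\kappa$. With $\bar\lambda_j\equiv\lim\<\bar D_j\>$, the perturbations satisfy $\|D_j-\bar D_j\|\le3\ve_0$ and $|\lambda_j-\bar\lambda_j|\le3\ve_0$. The constants found below do not depend on the grid or on the subsequence.

Let $\Pi_i$ be the projector onto block $i$. Define
\begin{gather*}
B_{i+1,i}=G\Pi_i\,,\qquad B_{i+2,i}=(GD_{i+1}G-\lambda_{i+1})\Pi_i\,,\\
B_{j+1,i}=GD_jB_{j,i}-\lambda_jD_{j-1}B_{j-1,i}\qquad(j\ge i+2)\,.
\end{gather*}
A source $g^i$ contributes $D_jB_{j,i}g^i$ to $x^j$, for $j>i$. In the absence of sources, for $j\ge t_0+2$,
\begin{equation}\label{eq:homog}
x^j=D_j\big(B_{j,t_0}x^{t_0}-\lambda_{t_0}B_{j,t_0+1}D_{t_0+1}x^{t_0-1}\big)\,.
\end{equation}
Let $\bar B_{j,i}$ be the same matrices built from $\bar D$ and $\bar\lambda$. They depend only on $j-i$ and on the block of $i$.

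\paragraph{The free limit.}
Let $n'$ be the total number of coordinates. For both values of $\ell$ we can write $G\Pi_j=\sqrt{n'/n}\,\Pi_{j+1}Y\Pi_j$, with $Y$ a GOE matrix of size $n'$. So Theorem \ref{thm:strong} applies to $\bar B_{j,i}$.

We compute in the standard Fock space model \cite{Shl98}. Let ${\mathcal K}$ be the $L^2$ space of the set of classes, weighted by their limiting proportions. A function $D$ of the class acts on $\bigoplus_{k\ge1}{\mathcal K}^{\otimes k}$ by multiplication on the first factor. Let $\ca x=\sqrt\mu\,(1\otimes x)$. Then $\ca^*$ vanishes on ${\mathcal K}$, and
\begin{equation}\label{eq:fock}
\ca^*D\,\ca=\<D\>\,I\,,
\end{equation}
where $\<D\>$ is $\mu$ times the mean of $D$. In the state given by the vector $1\in{\mathcal K}$, the operator $(\ca+\ca^*)/\sqrt\mu$ is standard semicircular and free from the multiplication operators. Under a faithful trace the norm is determined by the moments. Hence norms in this model are upper bounds for the limits in Theorem \ref{thm:strong}.

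We claim that, with $k=j-i$, the matrix $\bar B_{j,i}$ is represented by
\begin{equation}\label{eq:wick}
\sum_{p=0}^k\Pi_j\,\ca_1^{(p)}\bar D_{j-1}\,\ca_2^{(p)}\cdots\bar D_{i+1}\,\ca_k^{(p)}\,\Pi_i\,,\qquad
\ca_l^{(p)}=\begin{cases}\ca&\text{if }l\le p\,,\\ \ca^*&\text{if }l>p\,.\end{cases}
\end{equation}
This is clear for $k=1$. Multiply \eqref{eq:wick} on the left by $\Pi_{j+1}(\ca+\ca^*)\bar D_j$. The factor $\ca$ produces the words of length $k+1$ with $p\ge1$. The factor $\ca^*$, applied to the word with $p=0$, produces the remaining one. Applied to the other words it produces, by \eqref{eq:fock}, the term $\bar\lambda_j\bar D_{j-1}\bar B_{j-1,i}$ (or $\bar\lambda_j\Pi_i$ if $k=1$). This is exactly the term subtracted in the recursion, which proves the claim.

By \eqref{eq:fock}, $\|\bar D_l\ca\|_\op=\|\ca^*\bar D_l\|_\op\le\sqrt\kappa$. In each word, every $\bar D_l$ with at most one exception is followed by $\ca$ or preceded by $\ca^*$. Hence \eqref{eq:wick} has norm at most $C(k+1)\kappa^{k/2}$. Also, every word begins with $\ca$ or ends with $\ca^*$. It therefore has state zero, even after multiplication by $J_b$. With $\rho_0=\kappa^{1/4}$ and a constant $C_1$ depending only on $L,\kappa,\mu$, we conclude that almost surely
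\begin{equation}\label{eq:free}
\limsup_{n\to\infty}\|\bar B_{j,i}\|_\op\le\tfrac12C_1\rho_0^{j-i}\,,\qquad\frac1n{\rm Tr}(J_b\bar B_{j,i})\to0\,.
\end{equation}

\paragraph{Concentration.}
Fix $k\ge3$ and consider $1\le j-i\le k$. Let $G^\flat$ be the projection of $G$, in Frobenius norm, onto the convex set $\{\|\cdot\|_\op\le3\sqrt\mu\}$. Then $G^\flat=G$ w.o.p. The map $G\mapsto\bar B_{j,i}(G^\flat)$ is bounded in operator norm and Lipschitz in Frobenius norm, with constants $C_k$. Gaussian concentration and \eqref{eq:free} give, with probability at least $1-e^{-c_kn}$,
\begin{equation}\label{eq:bulk}
\|\bar B_{j,i}\|_\op\le C_1\rho_0^{j-i}\qquad(1\le j-i\le k)\,.
\end{equation}

The law of $\bar B_{j,i}(G^\flat)$ is invariant under conjugation by signed permutations that preserve the classes. Its expectation is thus a linear combination of the $J_b$, and by \eqref{eq:free} the coefficients tend to zero. For $\zeta>0$ and large $n$, uniformly over Euclidean unit vectors $x,x'$, concentration gives
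\[
\prob\{|x^*\bar B_{j,i}(G^\flat)x'|>\zeta/2\}\le2e^{-c_k\zeta^2n}\,.
\]
For each set of $\lfloor9\ve_0n\rfloor$ coordinates, take a $1/4$-net of the unit vectors supported on it. The union of these nets has at most $\exp\{Cn\ve_0\log(1/\ve_0)\}$ points. If $\ve_0$ is small in terms of $k$ and $\zeta$, a union bound shows that, with probability at least $1-e^{-c(k,\zeta)n}$,
\begin{equation}\label{eq:sparse}
\text{every submatrix of $\bar B_{j,i}$ with at most $9\ve_0n$ rows and columns has norm at most $\zeta$.}
\end{equation}

\paragraph{Perturbation.}
Assume \eqref{eq:bulk}, \eqref{eq:sparse} and $G=G^\flat$. Replacing $\lambda_j$ by $\bar\lambda_j$ changes $B_{j,i}$ by at most $C_k\ve_0$ in operator norm, so suppose first that $\lambda_j=\bar\lambda_j$. Let $E_j=D_j-\bar D_j$. At most $9\ve_0n$ entries of $E_j$ exceed $\sqrt{\ve_0}$ in absolute value. Splitting $E_j$ and $E_i$ accordingly, we get from \eqref{eq:sparse}
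\begin{equation}\label{eq:EBE}
\|E_j\bar B_{j,i}E_i\|_\op\le4L^2\zeta+C_k\sqrt{\ve_0}\,.
\end{equation}
Treating the terms in $E_l$ as sources gives $B_{j,i}=\bar B_{j,i}+\sum_{i<l<j}\bar B_{j,l}E_lB_{l,i}$. Iterating,
\[
B_{j,i}=\sum_{p\ge0}\ \sum_{i<l_1<\dots<l_p<j}\bar B_{j,l_p}E_{l_p}\bar B_{l_p,l_{p-1}}\cdots E_{l_1}\bar B_{l_1,i}\,.
\]
We bound the terms with $p\le1$ by \eqref{eq:bulk} and $\|E_l\|_\op\le2L$. Each term with $p\ge2$ contains a factor of the form \eqref{eq:EBE}. Restoring the $\lambda_j$, we obtain
\[
\|B_{j,i}\|_\op\le(C_1+2LkC_1^2)\rho_0^{j-i}+C_k(\zeta+\sqrt{\ve_0})\,.
\]
Choose $k$ large, then $\zeta$ small, and then $\ve_0$ small. The right side becomes as small as we wish for $k-2\le j-i\le k$. By \eqref{eq:homog}, any $k$ consecutive steps without sources then reduce $\|x^j\|+\|x^{j-1}\|$ by a factor of at least $2$. A single step increases it by at most a constant factor. The lemma follows with $\rho=2^{-1/k}$, by linearity and by summing a geometric series over the sources. \qed

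\section{Proof of the probability lemmas}\label{app:prob}

\subsection{Proof of Lemma \ref{lem:finite}}

This is the argument of \cite{Bol14,BM11} after orthogonalization. The correspondence $Q_l\mapsto\Xi_l$ is linear. Hence \eqref{eq:regression} determines a unique element $Q_j^\dagger=\sum_ib_{j,i}Q_i$ of the span of $Q_0,\dots,Q_{j-1}$. The identity $\<Q_j^\dagger,Q_l\>=\<Q_j,\Xi_l\>$ extends to all $l$. Indeed, the part of $Q_l$ orthogonal to that span corresponds to a centered gaussian variable independent of $Q_j$. Thus both $\Xi_j$ and $Q_j^\dagger$ depend linearly on $Q_j$.

We use induction on $j$. By linearity, we may subtract from $q^j$ a deterministic combination of earlier vectors, so that $Q_j$ is orthogonal to the earlier $Q_i$. If $Q_j=0$, then $\|Gq^j\|\simeq0$. In this case we discard $q^j$ and replace $Gq^j$ by $0$, which changes each later vector by an amount $\simeq0$ in norm. We may therefore assume that $Q_0,\dots,Q_j$ are orthogonal and non-zero.

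Let $P$ project onto the span of $q^0,\dots,q^{j-1}$. Then $\|Pq^j\|\simeq0$. Up to an error $\simeq0$ in norm, $Gq^j$ equals $PGq^j+P^\perp GP^\perp q^j$. For $l<j$,
\[
\<Gq^j,q^l\>=\<q^j,Gq^l\>\simeq\<Q_j,\Xi_l+Q_l^\dagger\>=\<Q_j,\Xi_l\>\,.
\]
So $\|PGq^j-\sum_ib_{j,i}q^i\|\simeq0$. By Lemma \ref{lem:cond}, the second term has the conditional law of $P^\perp G'P^\perp q^j$. Since $P$ has bounded rank, this vector equals $\|Q_j\|\,g$ up to an error $\simeq0$ in norm. Here $g$ is a standard gaussian vector on the block of $Gq^j$, independent of the past.

It remains to append $g$ to a tuple that converges in the sense of $\Rightarrow$. Closeness to a given law in $W_2$ follows from closeness of the second moment and of the integrals of finitely many bounded Lipschitz functions. These hold w.o.p., by a chi-square tail bound and by Hoeffding's inequality conditionally on the past. \qed

\subsection{Proof of Lemma \ref{lem:cont}}

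In each case, suppose that there are counterexamples with $\zeta'_k\to0$ and times $t_k$. Passing to a subsequence, the $t_k$ lie in one residue class and tend to infinity, or (in case $(a)$ only) are constant. Write $\bar f$ for the limit function of that class. We use Skorokhod's theorem to turn weak convergence into almost sure convergence.

$(a)$ The laws $\pi_k$ are tight. Along a subsequence, $\pi_k$ and $\pi_k'$ have a common weak limit $\pi$. This limit is dominated by $B$ times the product of Lebesgue measure and the law of $S$. So the exceptional sets in (A2) and (A3) are $\pi$-null. By bounded convergence, the two integrals have the same limit, a contradiction.

$(b)$ The quadruple $(U_k,U_k',U_k'',S_k')$ converges to $(U,U,U,S)$, where $(U,S)$ has law $\bar\pi_t$. By (A3), the slope converges almost surely to $\bar f'(U,S)$. So does $\bar f'(U_k,S_k')$, by almost everywhere continuity. Bounded convergence gives a contradiction.

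$(c)$ The $f_t$ are uniformly Lipschitz in $x$. Hence the first limit in (A3) holds for almost every $s$ and \emph{every} $x$. The integrand therefore tends to zero almost surely. It is uniformly integrable, because it is at most $C(1+x^2+|s|^2)$ and $\pi_k'\to\pi$ in $W_2$. This is again a contradiction. \qed

\subsection{Proof of Lemma \ref{lem:limit}}

$(a)$ We have $M_0\ne0$. If $M_0,\dots,M_{t-1}$ are linearly independent, then $Z_t$ has positive variance given $S$ and the earlier $Z$'s. By (A2), $M_t$ is then not a function of these variables, whereas the earlier $M$'s on its block are. This proves linear independence, and also $v_t>0$.

Replace $\lambda_t$ in \eqref{eq:general} by $\<f_t'(Z_t)\>$, and apply Lemma \ref{lem:finite} with $q^t=m^t$. Gaussian integration by parts shows, inductively, that $b_t=\<f_t'(Z_t)\>\one_{t-1}$ solves \eqref{eq:regression}. Hence $u^{t+1}\Rightarrow\Xi_t=Z_{t+1}$ for the modified recursion. Suppose that the original and modified iterates differ by $\simeq0$ up to time $t$. Then $\lambda_t\simeq\<f_t'(Z_t)\>$, because $f_t'$ is bounded and almost everywhere continuous. So they also differ by $\simeq0$ at time $t+1$.

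$(b)$ We may rescale $V,V'$ to have variance exactly $\bar v_t$, and replace $f_t,f_{t'}$ by $\bar f_t$. By the Lipschitz bound and Lemma \ref{lem:cont}$(c)$, the total error is at most $\zeta$ for suitable $\zeta',t_1$. Let $c\in[-1,1]$ be the correlation of $V$ and $V'$. Let $a_k(S)$ be the coefficients of $z\mapsto\bar f_t(\sqrt{\bar v_t}z,S)$ in the orthonormal Hermite basis. Since $1-c^k\le k(1-c)$,
\[
\|\bar f_t(V)-\bar f_t(V')\|^2=2\sum_k\<a_k^2\>(1-c^k)\le2(1-c)\sum_kk\<a_k^2\>=2(1-c)\bar v_t\kappa_t=\kappa_t\,\sd(V-V')^2\,.
\]

$(c)$ Let $\Delta<\infty$ be the upper limit of $\sd(Z_t-Z_{t'})$. Since $\sd(Z_{t+1}-Z_{t'+1})=\|M_t-M_{t'}\|$, part $(b)$ gives $\Delta\le\sqrt\kappa\,\Delta$. Hence $\Delta=0$.

$(d)$ The functions $\sqrt{\Psi_t}$ are uniformly Lipschitz in $\sqrt v$. By Lemma \ref{lem:cont}$(c)$, it follows that $\Psi_t-\bar\Psi_t\to0$ locally uniformly. By attraction and continuity, there are $b>0$ and $k\ge1$ with the following property. Any orbit of the maps $\bar\Psi_j$ that starts at time $0$ within $b$ of $\bar v_0$ stays within $\zeta/2$ of $\bar v_j$, and is within $b/2$ of $\bar v_0$ at time $k\ell$.

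Take $t_1$ large and $\zeta'$ small. If $\tilde v_j$ is within $b$ of $\bar v_0$ at a time $j\sim0$, it then stays within $\zeta$ of $\bar v$ for $k\ell$ steps, and is again within $b$ at the end. Since $v_{t_0}-\bar v_{t_0}$ is small, the sequence is within $\zeta$ up to the first time $j\ge t_0$ with $j\sim0$, and within $b$ at that time. Induction completes the proof. \qed

\section{Proof of Proposition \ref{prop:converse}}\label{app:converse}

$(a)$ We use the variables of Section \ref{sec:reduction}. Suppose that \eqref{eq:freeze} holds for every $\ve$ and some $T(\ve)$. Lemma \ref{lem:limit}$(a)$ then gives $\|M_{2t+2}-M_{2t}\|\to0$. As $f_{2t+1}(u,w)=u-w$, it follows that $\sd(Z_{t+2}-Z_t)\to0$ along both parities. Thus $d_t\equiv{\rm Var}(Z_{t+2}|Z_t)$ tends to zero. It is positive, by linear independence of the $M_t$. Conditional integration by parts and Cauchy--Schwarz give
\[
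d_{t+1}=\min_{b\in\R}\|M_{t+2}-bM_t\|^2\ge\big\<{\rm Var}(M_{t+2}|Z_t,S)\big\>\ge d_t\,\big\|\E\{f'_{t+2}(Z_{t+2})|Z_t,S\}\big\|^2\,.
\]
By Lemma \ref{lem:cont}$(b)$, the last factor is $\kappa_t+o(1)$. Hence $d_{t+2}\ge(\kappa_*-o(1))d_t\ge d_t$ for large $t$, a contradiction.

$(b)$ The map $\Phi$ is non-decreasing and real analytic on $(0,\infty)$. Since $\tau_*^2$ is not attracting, there is $b>0$ such that either $\Phi(v)\ge v$ on $[\tau_*^2,\tau_*^2+b]$, or $\Phi(v)\le v$ on $[\tau_*^2-b,\tau_*^2]$.

In the first case, rescale $w$ so that $\sigma^2$ increases by $\zeta\in(0,b/4)$, and keep the functions $\eta_t$. By monotonicity, the new state evolution satisfies $\tilde\tau_t^2\ge\tau_t^2+\zeta$. At large times it increases by at least $\zeta/2$ per step while it lies in $[\tau_*^2,\tau_*^2+b]$. It therefore exceeds $\tau_*^2+b$ infinitely often. Hence, at some time $t(\zeta)\ge1$, the predicted mean square errors $\delta(\tilde\tau_t^2-\sigma^2-\zeta)$ and $\delta(\tau_t^2-\sigma^2)$ differ by at least $\delta b/2$.

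Now let $\zeta=\zeta_N$ tend to zero so slowly that the error in Lemma \ref{lem:limit}$(a)$ at iteration $t(\zeta_N)$ still tends to zero in probability. The rescaled noise has the original limit law. However, \eqref{eq:main} fails with probability tending to one for $\psi(x,x')=(x-x')^2$ and $\ve=\delta b/4$. The second case is treated in the same way, by decreasing $\sigma^2$. \qed

\end{document}
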